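# A Harnack inequality and universal energy estimates for the critical fractional Lane–Emden system

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study nonnegative local solutions of
$$(-\Delta)^s u=v^p,\qquad (-\Delta)^s v=u^q,\qquad 0<s\le 1,\quad 1<p\le q,$$
with $(p,q)$ on the critical hyperbola, where no universal pointwise bound exists. We prove that every solution in $B_{4R}$ satisfies
$$\sup_{B_R}u\cdot\inf_{B_R}v\le CR^{2s-n},\qquad \int_{B_R}(u^{q+1}+v^{p+1})\le C,$$
with $C=C(n,s,p)$. No bound on the energy or on the exterior values is assumed. This extends Schoen's estimates for the Yamabe equation to a system without conformal invariance. We also show that a solution concentrates at a bounded number of points, all at comparable scales, and that every positive entire solution is radial and has finite energy.

## 1. Introduction and main results

The fractional Laplacian generates the isotropic stable processes and is the basic model for diffusion with long jumps. For $0<s<1$ it is given by
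$$(-\Delta)^su(x)=C_{n,s}\,PV\int_{\mathbb R^n}\frac{u(x)-u(y)}{|x-y|^{n+2s}}\,dy .$$
It acts, in the sense of distributions, on the space $\mathcal L_{2s}$ of functions integrable against $(1+|x|)^{-n-2s}$. We also allow $s=1$. For $n>2s$, consider
$$(-\Delta)^su=v^p,\qquad(-\Delta)^sv=u^q\qquad\text{in }\Omega\subset\mathbb R^n.\tag{1.1}$$
A *solution* is a pair $u,v\in\mathcal L_{2s}$, nonnegative in $\mathbb R^n$ and continuous in $\Omega$, which satisfies (1.1) in the sense of distributions.

The theory of (1.1) is governed by the critical hyperbola
$$\frac n{p+1}+\frac n{q+1}=n-2s.\tag{1.2}$$
The Lane–Emden conjecture asserts that there are no positive entire solutions below it. For $s=1$ this was proved by Souplet [16] when $n\le4$, and recently in all dimensions in [13]. The fractional case is due to Mei and Wei [12]; see also [9].

Liouville theorems of this kind lead to universal pointwise bounds by the blow-up method of Poláčik, Quittner and Souplet [14]. Chen, Li, Wu and Xin [3] made that method available for nonlocal equations in unbounded domains. They showed that the interior estimates for nonnegative solutions need no global norm.

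On the hyperbola the situation is different. Lieb's extremals for the Hardy–Littlewood–Sobolev inequality [11] give positive entire solutions, and their dilations violate every pointwise bound.

To see what can replace such a bound, consider first the equation $-\Delta u=u^{\frac{n+2}{n-2}}$ in $B_{3R}$. Schoen proved that its positive solutions satisfy
$$\sup_{B_R}u\cdot\inf_{B_{2R}}u\le CR^{2-n},\qquad\int_{B_R}u^{\frac{2n}{n-2}}\le C;$$
see Li and Zhang [10]. Estimates of this type are the starting point of the compactness theory for the Yamabe and Nirenberg problems; for the fractional setting see Jin, Li and Xiong [8]. Their proofs use the Kelvin transform, either directly or through the classification theorems of [2, 4].

For $p\neq q$ the system (1.1) is not invariant under the Kelvin transform. Its concentration has been analysed for solutions of least energy by Guerra [6] and by Choi and Kim [5]. For $s=1$, its entire solutions were recently classified by Guo, Hu, Peng and Yuan [7]. This leaves the following question.

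*Do arbitrary local solutions of (1.1) satisfy a universal estimate on the critical hyperbola?*

We show that they do. Throughout the paper,
$$0<s\le1,\qquad 1<p\le q,\qquad\text{(1.2) holds},$$
and we write
$$\lambda=n-2s,\qquad a=\frac n{q+1},\qquad b=\frac n{p+1},\qquad\gamma_0=\min\{\lambda,\lambda p-2s\}.$$

**Theorem 1.1.** *There is $C=C(n,s,p)$ such that every solution of (1.1) in $B_{4R}$ satisfies*
$$\sup_{B_R}\big(u+v^{\frac{p+1}{q+1}}\big)\cdot\inf_{B_R}v\le CR^{2s-n}\tag{1.3}$$
*and*
$$\int_{B_R}\big(u^{q+1}+v^{p+1}\big)\,dx\le C.\tag{1.4}$$

In an arbitrary domain, bounded or not, this applies around each point $x$ with $R=\frac14\operatorname{dist}(x,\partial\Omega)$.

**Remark 1.2.** The form of (1.3) is sharp. Let $(U,V)$ be a positive entire solution, so that $V\asymp(1+|x|)^{-\lambda}$ by Corollary 1.4 below. For the solutions $(\ell^{-a}U(x/\ell),\ell^{-b}V(x/\ell))$, the product $\sup_{B_1}u\cdot\inf_{B_1}v$ stays bounded below as $\ell\to0$. The roles of $u$ and $v$ cannot be exchanged in general. Indeed, $\sup_{B_1}v\cdot\inf_{B_1}u\ge c\int_{B_{1/\ell}}V^p$, which is unbounded if $p\le n/\lambda$.

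The energy estimate follows from a pointwise description of all local solutions.

**Theorem 1.3.** *Let $a<\gamma<\gamma_0$. There is $C=C(n,s,p,\gamma)$ with the following property. For every solution in $B_4$ there are $\ell>0$ and at most $C$ points $y_j$ such that, in $B_1$,*
$$u(x)\le C+C\sum_j\frac{\ell^{\gamma-a}}{(\ell+|x-y_j|)^{\gamma}},\qquad v(x)\le C+C\sum_j\frac{\ell^{\lambda-b}}{(\ell+|x-y_j|)^{\lambda}}.\tag{1.5}$$

**Corollary 1.4.** *Every nontrivial solution in $\mathbb R^n$ is radial and nonincreasing about some point. It satisfies $v\asymp(1+|x|)^{-\lambda}$ and $u=O(|x|^{-\gamma})$ for every $\gamma<\gamma_0$. In particular, its energy is finite.*

To our knowledge, Theorems 1.1 and 1.3 are new for $p\ne q$, also when $s=1$. Corollary 1.4 is a fractional counterpart of the symmetry result in [7]. We do not treat $\min\{p,q\}\le1$ or the uniqueness of the radial solution. Our constants come from compactness arguments.

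The proof has three ingredients.

1. A one-dimensional Pohozaev identity shows that radial entire solutions decay fast.
2. Near a point where a solution resembles a radial one, this decay persists up to a fixed fraction of the distance to the boundary. This proves the theorems in any ball which contains no *bad* point, that is, no concentration point with a nonradial shape.
3. Each bad point contributes a fixed amount to the defect in a localized virial inequality. By the second step, the localization error is at most a constant plus a small multiple of the number of bad points. So this number is finite, and a balance of forces then yields radial symmetry.

The virial inequality compares the intervals that superlevel sets cut out on parallel lines. This idea belongs to continuous Steiner symmetrization [1], and interval comparisons are the basis of the subcritical theorem in [13]. We prove the version we need, which retains the defect term, because at criticality no other positive term is left.

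Section 2 contains local estimates. Section 3 treats symmetry and decay in $\mathbb R^n$, and Section 4 the behaviour near a radial solution. The main results are proved in Section 5.

## 2. Local estimates

We write $f=v^p$, $g=u^q$ and $\langle x\rangle=1+|x|$. The fundamental solution of $(-\Delta)^s$ is $K(x)=c_{n,s}|x|^{-\lambda}$. We have
$$a+b=\lambda,\qquad pb=a+2s,\qquad qa=b+2s,\qquad a\le b.$$
The scaling $(u,v)\mapsto(r^au(r\,\cdot),r^bv(r\,\cdot))$ preserves (1.1) and the energy. The quantity
$$M=\max\{u^{1/a},v^{1/b}\}$$
scales like an inverse length.

Since $\lambda\ge2a$, we have $q\lambda\ge 2n-\lambda>n$. Also $q(\lambda p-2s)=n+2s(p+1)$. Hence $q\gamma_0>n$, and in particular $\gamma_0>a$. It suffices to prove Theorem 1.3 for $\gamma$ close to $\gamma_0$. We therefore fix $\gamma\in(a,\gamma_0)$ with
$$\gamma(q+1)>n+\gamma_0,\qquad\text{and hence}\qquad\gamma q>n.\tag{2.1}$$

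We use three standard facts. They follow from the Green function and Poisson kernel of a ball and from the maximum principle; see [3, 15]. Let $w\in\mathcal L_{2s}$ be nonnegative in $\mathbb R^n$ and continuous in $B_L$, with $(-\Delta)^sw=h\ge0$ in $B_L$. Let $r\le\frac34L$.

**(P1)** $\inf_{B_r}w\ge c\big(r^{-\lambda}\int_{B_r}h+r^{-n}\int_{B_r}w\big)$. In particular, the infimum over a subball of comparable radius is at most $C\inf_{B_r}w$.

**(P2)** If $h=0$, then $\sup_{B_r}(w+r|\nabla w|)\le C\inf_{B_r}w$.

**(P3)** If $0\le h_1\le h$, and $h_1$ is bounded and supported in $B_{L/2}$, then $w-K*h_1\ge-CL^{-\lambda}\int h_1$ in $\mathbb R^n$.

We also use the Hölder and Schauder estimates of [3]. For nonnegative $w$, they bound $w$ in $C^{2s-\epsilon}(B_{1/2})$ by $\|w\|_{L^\infty(B_1)}+\|h\|_{L^\infty(B_1)}$. If $2s+\alpha\notin\mathbb N$, they bound it in $C^{2s+\alpha}(B_{1/2})$ by $\|w\|_{L^\infty(B_1)}+\|h\|_{C^\alpha(B_1)}$. They extend to distributional solutions by mollification and are classical for $s=1$. Iterating them gives, for some $\beta>0$:

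**(P4)** Let $u,v\ge0$ solve $(-\Delta)^su=c_1v^p$ and $(-\Delta)^sv=c_2u^q$ in $B_2$, with $c_1,c_2\in[0,1]$. If $u,v\le A$ in $B_2$, then their $C^{1,\beta}(B_1)$ norms are at most $C_A$.

**Lemma 2.1.** *Let $(u,v)$ be a solution in $B_{4r}$. Then $\inf_{B_r}u\le Cr^{-a}$, and*
$$|u-K*(f1_{B_r})|\le C\inf_{B_r}u\quad\text{in }B_{r/2}.\tag{2.2}$$
*The same holds with $v,g,b$ in place of $u,f,a$.*

*Proof.* Let $\bar u,\bar v$ be the infima over $B_r$. By (P1), $r^{2s}\bar v^p\le C\bar u$ and $r^{2s}\bar u^q\le C\bar v$. Since $pq>1$, this gives the bounds on the infima. By (P1) and (P3), the function $u-K*(f1_{B_r})+C\bar u$ is nonnegative. It is $s$-harmonic in $B_r$, and its infimum over $B_{r/2}$ is at most $C'\bar u$. Now apply (P2). ∎

Letting $r\to\infty$, we see that every entire solution satisfies
$$u=K*f,\qquad v=K*g.\tag{2.3}$$
In particular, it is either positive or trivial.

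Suppose that $(u_k,v_k)$ are solutions with $M_k\le A$ in $B_{L_k}$, where $L_k\to\infty$. By (P4), a subsequence converges in $C^1_{loc}$. Passing to the limit in (2.2), and then letting $r\to\infty$, shows that the limit is a bounded entire solution. We refer to this as *compactness*.

**Lemma 2.2.** *Let $(u,v)$ be a solution in $B_4$ with $M\le A$ in $B_2$. Then*
$$\sup_{B_1}u\le C_A\inf_{B_2}u,\qquad \sup_{B_1}v\le C_A\inf_{B_2}v.$$
*If also $M(0)=1$, then $\int_{B_1}g\ge c_A>0$.*

*Proof.* Let $\bar u,\bar v$ be the infima over $B_2$. By (P1), $\int_{B_2}f\le C\bar u$ and $\int_{B_2}g\le C\bar v$. So $\bar v^p\le C\bar u$ and $\bar u^q\le C\bar v$.

We apply (2.2) on small balls inside $B_2$. The inequality $\|K*h\|_\infty\le C\|h\|_1^{2s/n}\|h\|_\infty^{\lambda/n}$ gives $v\le C\bar v^{2s/n}$ in $B_{3/2}$. If $v\le C\bar v^{\mu}$ in some ball, then in slightly smaller balls
$$u\le C(\bar u+\bar v^{p\mu}),\qquad v\le C(\bar v+\bar u^q+\bar v^{pq\mu})\le C(\bar v+\bar v^{pq\mu}).$$
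After finitely many steps we reach $v\le C\bar v$, and then $u\le C\bar u$, in $B_1$.

If $M(0)=1$, then $\bar u\ge c$ or $\bar v\ge c$. The second case implies the first. ∎

Concentration points are selected with an auxiliary function, as in [3]. Put $A_0=2^{\lambda/a}$.

**Lemma 2.3.** *Let $\overline{B_r(x)}\subset\Omega$ and $M(x)>0$. There is a ball $B_d(y)\subset B_r(x)$ such that*
$$M(y)^ad^\lambda\ge M(x)^ar^\lambda,\qquad M(y)d\ge M(x)r,\qquad M\le A_0M(y)\ \text{ in }B_{d/2}(y).$$
*If $M(x)r\ge8$, then also $\int_{B_d(y)}g\ge cM(y)^{-a}$.*

*Proof.* Let $y$ maximize $M(z)(r-|z-x|)^{\lambda/a}$, and put $d=r-|y-x|$. The three inequalities follow from maximality, $d\le r$ and $\lambda\ge a$. The last assertion is Lemma 2.2 after scaling. ∎

## 3. Symmetry and decay in the whole space

In this section $(u,v)$ is a bounded positive entire solution. We call it a *profile* if $u$ and $v$ are radial and nonincreasing about a common point $z$. By Lemma 2.1, every profile satisfies
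$$M(x)|x-z|\le C(n,s,p).\tag{3.1}$$

**Lemma 3.1.** *Every profile satisfies $v\asymp\langle x\rangle^{-\lambda}$ and $u=O(\langle x\rangle^{-\gamma})$.*

*Proof.* Take $z=0$.

*Step 1. Comparison of the components.* We first prove the inequality
$$\frac{u^{q+1}}{q+1}\le\frac{v^{p+1}}{p+1},\tag{3.2}$$
which for $s=1$ appears in [16]. Put $\nu=\frac{p+1}{q+1}\le1$ and $c=\nu^{-1/(q+1)}$. Then (3.2) says that $u\le cv^\nu$. The difference $u-cv^\nu$ vanishes at infinity. At a positive maximum, the concavity of $t^\nu$ would give
$$0\le(-\Delta)^s(u-cv^\nu)\le v^p-c\nu v^{\nu-1}u^q<0 .$$
This proves (3.2).

*Step 2. A one-dimensional identity.* Put $U(t)=e^{at}u(e^t)$ and $V(t)=e^{bt}v(e^t)$. These functions are bounded by (3.1). Let $\bar K(r)=\int_{S^{n-1}}K(re_1-\omega)\,d\omega$. Since $K$ is subharmonic away from the origin, $\bar K$ is nondecreasing on $[0,1)$. Define
$$k(t)=e^{at}\bar K(e^t)=e^{-bt}\bar K(e^{-t})\in L^1(\mathbb R).$$
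Then $e^{-at}k(t)$ is nondecreasing for $t<0$, and $e^{bt}k(t)$ is nonincreasing for $t>0$. By (2.3),
$$U(\tau)=\int k(\tau-t)V^p(t)\,dt,\qquad V(t)=\int k(\tau-t)U^q(\tau)\,d\tau .$$
Write $U=U_-+U_+$ and $V=V_-+V_+$ by splitting these integrals at $0$. We claim that
$$\int_{-\infty}^0\big(V^p\,dV_-+U^q\,dU_-\big)=0 .$$
If $k$ is replaced by a smooth compactly supported kernel, the two double integrals cancel. The general case follows by approximating $k$ in $L^1$. Indeed, after integration by parts, both terms are continuous under uniform convergence of $V_-$ and $U_-$. Therefore
$$\frac{V(0)^{p+1}}{p+1}+\frac{U(0)^{q+1}}{q+1}=\int_{-\infty}^0\big(V^p\,dV_++U^q\,dU_+\big).\tag{3.3}$$

Let $m=\min_{[-T,T]}V$. Since $e^{-bt}V_+(t)$ is nondecreasing for $t<0$,
$$\int_{-\infty}^0V^p\,dV_+\ge m^p(1-e^{-bT})V_+(0).$$
The function $U_+(\tau)-m^p\int_0^Tk(\tau-t)\,dt$ is nondecreasing for $\tau<0$. Hence
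$$\int_{-\infty}^0U^q\,dU_+\ge m^p\int_{-\infty}^0U^q(\tau)\big(k(\tau)-k(\tau-T)\big)d\tau\ge m^p(1-e^{-aT})V_-(0).$$
With (3.2) and (3.3), this gives $(1-e^{-aT})m^p\le\frac2{p+1}V(0)^p$.

Now $p>1$, and by scaling the argument applies at every $t$. So there are $T,\delta>0$ such that $\psi=\log V$ satisfies
$$\min_{[t-T,t+T]}\psi\le\psi(t)-\delta\qquad\text{for all }t\in\mathbb R.$$

*Step 3. Decay.* Starting from a large $t_0$, choose $t_j$ with $|t_{j+1}-t_j|\le T$ and $\psi(t_j)\le\sup\psi-j\delta$. This sequence cannot enter $[-T,0]$. That would take at least $t_0/T$ steps, whereas $\psi$ is bounded below on $[-T,0]$. Thus $t_j\to+\infty$.

Every $t\ge t_0$ lies in some $[t_j,t_j+T]$ with $j\ge(t-t_0)/T-1$. Since $v$ is nonincreasing, $\psi(t)\le\psi(t_j)+bT$. Hence $v=O(|x|^{-\beta})$ with $\beta=b+\delta/T>b$.

By (2.3), the bound $v=O(|x|^{-\beta})$ gives $u=O(|x|^{-\beta'})$ for all $\beta'<\min\{\lambda,p\beta-2s\}$. The analogous implication holds from $u$ to $v$. Each round multiplies $\beta-b$ by almost $pq$, until every $\beta<\lambda$ is reached. So $u=O(|x|^{-\gamma})$. Finally, $\gamma q>n$ gives $v=K*g\asymp\langle x\rangle^{-\lambda}$. ∎

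We now turn to solutions that are not known to be radial. Fix $e\in S^{n-1}$. A *$v$-chord* of level $t>0$ is a component $I$ of the intersection of $\{v>t\}$ with a line $z+\mathbb Re$, $z\in e^\perp$. Let $dI$ denote summation over components followed by integration in $dz\,d(t^p)$. Define $u$-chords $J$ and $dJ$ in the same way, using $d(t^q)$. Then
$$\int\Big(\int_I\psi\Big)dI=\int_{\mathbb R^n}\psi f,\qquad v=\int v_J\,dJ,\quad\text{where } v_J(x)=\int_JK(x-y)\,dy .$$

By (P1) and Lemma 2.1,
$$|\{v>t\}\cap B_r(x)|\le Ct^{-1}r^{n-b}.\tag{3.4}$$
So the directions for which the chord of level $t$ through $x$ is longer than $2r$ have measure at most $Ct^{-1}r^{-b}$. Fix $0<\kappa<\min\{1,a\}$, and let $\mathbb E_e$ denote the average over directions. For the chords of level $t$ through a given point, we obtain
$$\mathbb E_e|I|^\kappa\le Ct^{-\kappa/b},\qquad\mathbb E_e|J|^\kappa\le Ct^{-\kappa/a}.\tag{3.5}$$
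In particular, almost all chords are bounded for almost every $e$.

For a bounded chord $I$, let $x_I^-,x_I^+$ be its endpoints, in the order given by $e$. Let $c_I$ be the $e$-coordinate of its midpoint. For bounded chords $I,J$, lying on distinct lines if $n\ge2$, set
$$W=\int_I\!\int_JK(x-y),\qquad W_e=\int_I\!\int_JK(x-y)\frac{((x-y)\cdot e)^2}{|x-y|^2},$$
$$D(I,J)=v_J(x_I^+)-v_J(x_I^-),\qquad T(I,J)=W-\frac{|I|}2\big(v_J(x_I^+)+v_J(x_I^-)\big).$$
Define $D(J,I)$ and $T(J,I)$ by exchanging the roles of the chords.

The force $D(I,J)$ is the derivative of $W$ under translation of $I$ along $e$. Hence $D(J,I)=-D(I,J)$. On the line of $I$, the function $v_J$ is symmetric about $c_J$ and strictly decreasing away from it. So $D(I,J)$ has the sign of $c_J-c_I$. The *defect*
$$S(I,J)=(c_J-c_I)D(I,J)$$
is therefore nonnegative, and it vanishes only when $c_I=c_J$.

Differentiate $W$ under a dilation of the $e$-coordinate of both chords. A change of variables gives the derivative $2W-\lambda W_e$. Differentiating the lengths and midpoints instead gives $2W-T(I,J)-T(J,I)-S$. Thus
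$$T(I,J)+T(J,I)=\lambda W_e-S(I,J).\tag{3.6}$$
If $I$ has level $t$, then $v(x_I^\pm)=t$, and so
$$\int D(I,J)\,dJ=0,\qquad\int|D(I,J)|\,dJ\le2t,\qquad\int T(I,J)\,dJ=\int_I(v-t).\tag{3.7}$$
The corresponding formulas hold for $u$-chords.

**Lemma 3.2.** *The solution is a profile in each of the following cases:*

*(i) for almost every $e$, we have $S=0$ for almost all pairs of chords;*

*(ii) $\int_{\mathbb R^n}v^p|\nabla v|<\infty$.*

*Proof.* (i) For almost every $e$, almost all chords have the same midpoint coordinate $c(e)$. By continuity, $u$ and $v$ are symmetric about the hyperplane $\{x\cdot e=c(e)\}$ and nonincreasing away from it.

These directions are dense, so a nonempty set $\{v>t\}$ is convex. Its recession cone is invariant under a dense set of linear reflections. The cone is therefore $\{0\}$ or $\mathbb R^n$, and (3.4) excludes the second case. So the set is bounded, and its centroid lies on all the hyperplanes. Hence $u$ and $v$ are radial and nonincreasing about that point.

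(ii) By (3.7) and the area formula on lines, $\iint|D|\,dI\,dJ\le2p\int v^p|\nabla v|<\infty$. Fubini's theorem and (3.7) then give
$$\iint(\arctan c_J-\arctan c_I)\,D(I,J)\,dI\,dJ=0.$$
The integrand is positive unless $c_I=c_J$, so (i) applies. ∎

Define the regularity scale
$$\rho(x)=\sup\{r>0:\ M\le1/r\text{ in }B_r(x)\}.$$
Then $u\le\rho^{-a}$ and $v\le\rho^{-b}$. By (P4), $|\nabla v|\le C\rho^{-b-1}$.

**Lemma 3.3.** *Let $\varphi(x)=e^{-|x|/R}$ and $\varphi_I=\inf_I\varphi$. Then*
$$\mathbb E_e\iint\min\{\varphi_I,\varphi_J\}\,S(I,J)\,dI\,dJ\le CR^{-\kappa}\int_{\mathbb R^n}\varphi\,\rho^{\kappa-n}.\tag{3.8}$$

*Proof.* Since $T\le W$, identity (3.6) implies
$$\varphi_IT(I,J)+\varphi_JT(J,I)\le\min\{\varphi_I,\varphi_J\}(\lambda W_e-S)+|\varphi_I-\varphi_J|\,W.\tag{3.9}$$
Introduce the errors
$$E_1=\mathbb E_e\int\!\!\int_I(\varphi-\varphi_I)v\,dI+\mathbb E_e\int\!\!\int_J(\varphi-\varphi_J)u\,dJ,$$
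$$E_2=\iint|\varphi(x)-\varphi(y)|K(x-y)f(x)g(y)\,dx\,dy .$$
We integrate (3.9) and average over $e$. All terms are integrable, because $u$ and $v$ are bounded.

By (2.3), $|\int\varphi u^{q+1}-\int\varphi v^{p+1}|\le E_2$. So, by (3.7), the left side is at least
$$\frac bn\int\varphi v^{p+1}+\frac an\int\varphi u^{q+1}-E_1\ge\frac\lambda n\int\varphi v^{p+1}-E_1-E_2 .$$
Since $\mathbb E_e(\omega\cdot e)^2=1/n$ for unit vectors $\omega$, the term containing $W_e$ is at most $\frac\lambda n\int\varphi v^{p+1}$. The last term is at most $E_1+E_2$. Thus the left side of (3.8) is at most $2E_1+2E_2$.

On $I$ we have $\varphi-\varphi_I\le\varphi\,(|I|/R)^\kappa$. Therefore (3.5) gives
$$E_1\le CR^{-\kappa}\int\varphi\big(v^{p+1-\kappa/b}+u^{q+1-\kappa/a}\big)\le CR^{-\kappa}\int\varphi\rho^{\kappa-n}.$$

Next, $|\varphi(x)-\varphi(y)|\le(\varphi(x)+\varphi(y))(|x-y|/R)^\kappa$. We have $g\le\rho(x)^{-qa}$ in $B_{\rho(x)}(x)$, and $\int_{B_r(x)}g\le Cr^a$ for all $r$. Summing over dyadic shells gives
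$$\int K(x-y)|x-y|^\kappa g(y)\,dy\le C\rho(x)^{\kappa-b}.$$
Multiply by $\varphi f\le\varphi\rho^{-pb}$ and integrate in $x$. Together with the symmetric estimate, this gives the same bound for $E_2$. ∎

## 4. Estimates near a profile

**Proposition 4.1.** *Let $(u_k,v_k)$ be solutions with $M_k\le A$ in $B_{L_k}$, where $L_k\to\infty$. Suppose that they converge locally uniformly to a profile $(U,V)$. Then there are $\delta,\Lambda>0$ such that, for large $k$,*
$$u_k\le\Lambda\langle x\rangle^{-\gamma},\qquad v_k\le\Lambda\langle x\rangle^{-\lambda}\tag{4.1}$$
*in $B_{\delta L_k}$.*

*Proof.* Put $m=\int U^q$. By Lemma 3.1, we can take $\Lambda$ so large that $(U,V)$ satisfies (4.1) with $\Lambda/2$. One more lower bound on $\Lambda$ is imposed at the end.

Let $R_k\le L_k/2$ be the largest radius such that (4.1) holds in $B_{R_k}$. Then $R_k\to\infty$. Suppose that $R_k/L_k\to0$ along a subsequence. We drop the index $k$. In Steps 1 and 2, constants may depend on $\Lambda$ and on the profile.

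*Step 1. The Pohozaev identity.* Fix a smooth radial nonincreasing $\eta$, equal to $1$ in $B_{1/2}$ and supported in $B_1$. Let $r=\tau R$ with $\tau\in(0,\frac14]$ fixed, and put $\eta_r=\eta(\cdot/r)$. Define
$$u^r=u-K*(\eta_rf),\qquad v^r=v-K*(\eta_rg).$$
Integration by parts gives
$$\int\eta_rf\,(bv+x\cdot\nabla v)=-\int x\cdot\nabla\eta_r\,\frac{v^{p+1}}{p+1},$$
and a similar identity holds for $u$. In the sum, the contributions of $K*(\eta_rg)$ and $K*(\eta_rf)$ cancel, because $K$ is homogeneous of degree $-(a+b)$. Hence
$$\int\eta_rf\,(bv^r+x\cdot\nabla v^r)+\int\eta_rg\,(au^r+x\cdot\nabla u^r)=-\int x\cdot\nabla\eta_r\Big(\frac{v^{p+1}}{p+1}+\frac{u^{q+1}}{q+1}\Big).\tag{4.2}$$

By (4.1) and (2.1),
$$\int\eta_rg\to m,\qquad r^{-\lambda}\int\eta_rf\le Cr^{-\gamma_0}\log r .$$
The logarithm is needed only when $p=n/\lambda$. By (P3), the functions
$$\tilde u=u^r+CL^{-\lambda}\int\eta_rf,\qquad\tilde v=v^r+CL^{-\lambda}\int\eta_rg$$
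are nonnegative in $\mathbb R^n$. They are $s$-harmonic in $B_{r/2}$. By (P2), there is $\theta=\theta(n,s,p)\in(0,\frac14)$ such that, in $B_{\theta r}$,
$$a\tilde u+x\cdot\nabla\tilde u\ge\tfrac a2\tilde u(0),\qquad b\tilde v+x\cdot\nabla\tilde v\ge\tfrac b2\tilde v(0).$$

The pair $(r^\gamma u(r\cdot),r^\lambda v(r\cdot))$ solves the system in (P4) with $c_1=r^{\gamma+2s-\lambda p}\le1$ and $c_2=r^{n-\gamma q}\le1$. So it is bounded in $C^1$ on compact subsets of $B_2\setminus\{0\}$. Consequently, for $\theta r\le|x|\le r$,
$$|u^r|+r|\nabla u^r|\le Cr^{-\gamma},\qquad|v^r|+r|\nabla v^r|\le Cr^{-\lambda}.$$
Inserting these bounds in (4.2), we obtain
$$\tilde v(0)\int_{B_{\theta r}}f+\tilde u(0)\int_{B_{\theta r}}g\le C\Big(r^{2s-\lambda p}+r^{n-\gamma(q+1)}+L^{-\lambda}\int\eta_rf\Big).\tag{4.3}$$

*Step 2. For $r=R/4$, we have*
$$\tilde u(0)=o(R^{-\gamma}),\qquad\tilde v(0)=o(R^{-\lambda}).\tag{4.4}$$
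The first assertion follows at once from (4.3).

For the second, suppose first that $p\ge n/\lambda$. Then $\liminf\int_{B_{\theta r}}f\ge\int V^p$. This integral is positive, and it is infinite when $p=n/\lambda$. So $r^{n-\lambda p}=o(\int_{B_{\theta r}}f)$ and $\int\eta_rf\le C\int_{B_{\theta r}}f$. The claim follows from (4.3) and (2.1).

Now let $p<n/\lambda$, so that $\gamma_0=\lambda p-2s$. Here the leading terms of (4.2) must be cancelled exactly. By (P2), along a subsequence, $R^\lambda\tilde v(R\,\cdot)$ converges in $C^1_{loc}(B_{1/8})$ to some $h\ge0$. Then
$$R^\lambda v(R\,\cdot)\to mK+h\ \text{ in }B_{1/8}\setminus\{0\},\qquad\liminf R^\lambda v(R\,\cdot)\ge mK\ \text{ in }\mathbb R^n\setminus\{0\}.\tag{4.5}$$
We use (4.2) with $r=\tau R$, $\tau<\frac1{16}$. We multiply it by $R^{\gamma_0}$ and let $k\to\infty$.

Since $\gamma q>n$, also $R^\lambda v^{r}(R\,\cdot)\to h$ in $C^1(\overline{B_\tau})$. By dominated convergence, the first term tends to
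$$\int\eta_\tau(mK+h)^p(bh+x\cdot\nabla h)=O(\tau^{n-\lambda p}).$$

By (4.3) and (P2), $|u^r|+r|\nabla u^r|\le C_\tau R^{-\gamma_0}$ in $B_{\theta r}$. The mass of $g$ concentrates in $|x|=o(R)$, and the annulus $\theta r\le|x|\le r$ contributes $o(1)$ by (2.1). So the second term equals $amR^{\gamma_0}u^r(0)+o(1)$. For fixed $N>1$, apply (P3) with $h_1=\eta_{NR}f$. Since $R/L\to0$, this gives
$$u^r(0)\ge(1-o(1))\int(\eta_{NR}-\eta_r)Kf-o(R^{-\gamma_0}).$$
By (4.5) and Fatou's lemma, followed by $N\to\infty$,
$$\liminf R^{\gamma_0}u^r(0)\ge\int(1-\eta_\tau)K\,(mK+h1_{B_{1/8}})^p .$$

The right side of (4.2) tends to
$$-\int x\cdot\nabla\eta_\tau\,\frac{(mK+h)^{p+1}}{p+1}=a\int(1-\eta_\tau)(mK)^{p+1}+O(\tau^{n-\lambda p}).$$
Here we integrated by parts and used $\lambda-\frac n{p+1}=a$.

Combining the three limits,
$$am\int_{B_{1/8}}(1-\eta_\tau)K\big[(mK+h)^p-(mK)^p\big]\le C\tau^{n-\lambda p},$$
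with $C$ independent of $\tau$. Letting $\tau\to0$ gives $h=0$. This proves (4.4).

*Step 3. Improvement of (4.1).* Keep $r=R/4$. Since $(-\Delta)^s\tilde v=(1-\eta_r)g$, (P1) and (4.4) give
$$\int_{B_{2R}\setminus B_{R/4}}g=o(1).$$
Suppose that $M(x)>32/R$ at some point with $\frac34R\le|x|\le\frac54R$. Lemma 2.3 in $B_{R/4}(x)$ would then bound this integral below by $cA^{-a}$. So there is no such point for large $k$.

We may therefore apply Lemma 2.2, with radius $R/8$, around each point of $\partial B_R$. Together with (P1), it gives
$$\sup_{\partial B_R}u\le C\inf_{B_{2R}}u,\qquad\sup_{\partial B_R}v\le C\inf_{B_{2R}}v,\qquad C=C(n,s,p).$$
At a point $z$ with $|z|=\theta r$, (4.4) and (P2) give $u(z)=o(R^{-\gamma})$ and $v(z)=(m+o(1))K(z)$. Hence, on $\partial B_R$,
$$u=o(R^{-\gamma}),\qquad v\le C_*mR^{-\lambda},$$
where $C_*$ is independent of $\Lambda$. If $\Lambda>2C_*m$, both inequalities in (4.1) are strict on $\partial B_R$. This contradicts the maximality of $R$. ∎

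For $M(y)>0$, define the rescaled pair
$$u_y(x)=M(y)^{-a}u\big(y+x/M(y)\big),\qquad v_y(x)=M(y)^{-b}v\big(y+x/M(y)\big).$$
Call $y$ *$\varepsilon$-regular* if $(u_y,v_y)$ is a solution in $B_{1/\varepsilon}$ and differs there from some profile by at most $\varepsilon$.

**Corollary 4.2.** *For every $A\geq 1$ there are $\varepsilon(A),\delta(A)\in(0,1)$ and $C(A)$ with the following property. If $y$ is $\varepsilon(A)$-regular and $M\le AM(y)$ in $B_r(y)\subset\Omega$, then*
$$u_y\le C(A)\langle x\rangle^{-\gamma},\qquad v_y\le C(A)\langle x\rangle^{-\lambda}\qquad\text{for }|x|\le\delta(A)M(y)r.$$

*Proof.* Otherwise take counterexamples with $\varepsilon=\delta=1/k$ and $C=k$. The rescaled pairs are uniformly bounded, so $L_k=M_k(y_k)r_k\to\infty$. By compactness, a subsequence converges to a positive entire solution. The centres of the nearby profiles are bounded by (3.1), so the limit is a profile. This contradicts Proposition 4.1. ∎

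For $N\ge8$, call $y$ *$N$-bad* if
$$B_{N/M(y)}(y)\subset\Omega,\qquad M\le A_0M(y)\text{ in this ball},\qquad y\text{ is not }\varepsilon_0\text{-regular}.$$
Here $\varepsilon_0=\min\{\varepsilon(A_0),\varepsilon(A_1)\}$. The constant $A_1$ is specified in the next proof and does not depend on $N$.

**Proposition 4.3.** *Let $(u,v)$ be a solution in $\Omega\supset B_4$ with no $N$-bad point in $B_3$. Put $1/\ell=\max_{\overline{B_2}}M$. Then*
$$\inf_{B_3}v\le C\ell^a,\tag{4.6}$$
*and (1.5) holds with at most $C$ points $y_j$. If there is at least one such point, then $\int_{B_2}g\ge c\ell^a$. The constants may depend on $N$.*

*Proof.* Suppose first that $1/\ell\ge2N$. Let $x$ be a maximum point of $M$ in $\overline{B_2}$, and apply Lemma 2.3 in $B_1(x)$. The resulting point $y$ satisfies $M(y)d/2\ge N$. It is not $N$-bad, so it is $\varepsilon(A_0)$-regular. Corollary 4.2, evaluated at distance $\delta(A_0)d/2$ from $y$, gives
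$$\inf_{B_3}v\le C_1M(y)^{-a}d^{-\lambda}\le C_1\ell^a,\tag{4.7}$$
where $C_1$ is determined by $C(A_0)$ and $\delta(A_0)$. If $1/\ell<2N$, then (4.6) follows from Lemma 2.1.

Next let $r_0\le\frac14$, and let $x\in B_1$ satisfy $M(x)\ge2N/r_0$. Lemma 2.3 in $B_{r_0}(x)$ gives an $\varepsilon_0$-regular point $y$ with $\int_{B_2}g\ge cM(y)^{-a}\ge c\ell^a$. By (P1),
$$\inf_{B_3}v\ge c_1M(y)^{-a},\qquad c_1=c_1(n,s,p).$$
Set $A_1=\max\{1,(C_1/c_1)^{1/a}\}$. Then (4.7) gives $M(y)\le1/\ell\le A_1M(y)$. So Corollary 4.2 applies in $B_{1/2}(y)$ with $A=A_1$. Choosing $r_0=\delta(A_1)/4$, we obtain
$$u(z)\le\frac{C\ell^{\gamma-a}}{(\ell+|z-y|)^\gamma},\qquad v(z)\le\frac{C\ell^{\lambda-b}}{(\ell+|z-y|)^\lambda}\qquad\text{for }z\in B_{r_0}(x).$$
A bounded number of these balls cover $B_1\cap\{M\ge2N/r_0\}$. This proves (1.5). ∎

## 5. A priori estimates

It remains to exclude bad points.

**Proposition 5.1.** *Every bounded positive entire solution is a profile.*

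*Proof.* After scaling, we may assume that $M\le1$. Then $\rho\ge1$.

*Step 1. Each bad point carries a fixed defect.* Say that a pair of chords $(I,J)$ *belongs to* $y$ if both chords lie in $B_{N/M(y)}(y)$ and the level of $I$ lies in $[M(y)^b/N,\,NM(y)^b]$. We claim that there is $N$ such that every $N$-bad point $y$ satisfies
$$\mathbb E_e\iint_{(I,J)\text{ belongs to }y}S\,dI\,dJ\ge\frac1N.\tag{5.1}$$

The left side is scale invariant. If the claim fails, rescale at counterexamples $y_N$ and let $N\to\infty$. By compactness, a subsequence converges in $C^1_{loc}$ to a bounded positive entire solution. This limit is not a profile, since the points $y_N$ are not $\varepsilon_0$-regular.

By Lemma 3.2(i), the limit has a set of triples $(e,I,J)$ of positive measure with bounded chords and $S>0$. By Sard's theorem on lines, we can choose a triple such that $\partial_ev\neq0$ at the ends of $I$ and $\partial_eu\ne0$ at the ends of $J$. Such chords persist under small changes of the direction, the lines and the levels, and under $C^1$ perturbations of the functions. Their defect stays bounded below. So the left side of (5.1) at $y_N$ is bounded below by a positive constant. This is a contradiction.

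Fix this $N$, and let $\mathcal B$ be the set of $N$-bad points. Suppose that $B_{3r}(z)\cap\mathcal B=\emptyset$. Then Proposition 4.3, rescaled, gives
$$\frac1{\rho(x)}\le\frac Cr+\sum_j\frac C{\ell+|x-y_j|}\qquad\text{in }B_{r/2}(z),$$
where $1/\ell=\max_{\overline{B_{2r}(z)}}M$. Consequently,
$$\int_{B_{r/2}(z)}\rho^{\kappa-n}\le Cr^\kappa,\qquad\int_{B_{r/2}(z)}\rho^{-n-1}\le\frac Cr+\frac C\ell.\tag{5.2}$$
The last term is needed only if there is at least one point $y_j$. In that case
$$\int_{B_{2r}(z)}g\ge c\ell^a\ge c'r^\lambda\inf_{B_{3r}(z)}v.\tag{5.3}$$

*Step 2. The set $\mathcal B$ is bounded.* For $i\ge0$, let
$$\mathcal B_i=\{y\in\mathcal B:\ 2^i\le1/M(y)<2^{i+1}\},$$
and let $\mathcal S_i$ be a maximal $2^i$-separated subset of $\mathcal B_i$. For $\delta\in(0,1)$ and $R\ge1/\delta$, put
$$Z=\sum_{2^i\le\delta R}\ \sum_{y\in\mathcal S_i}\varphi(y)<\infty,\qquad\varphi(x)=e^{-|x|/R}.$$
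A pair of chords belongs to a bounded number of points of $\bigcup_i\mathcal S_i$. Indeed, its level restricts $i$ to a bounded number of values, and its position then restricts $y$. If it belongs to a point $y$ counted in $Z$, then $\min\{\varphi_I,\varphi_J\}\ge e^{-2N}\varphi(y)$. By (5.1) and Lemma 3.3,
$$Z\le CR^{-\kappa}\int\varphi\rho^{\kappa-n},\tag{5.4}$$
with $C$ independent of $\delta$ and $R$.

We estimate this integral using $d(x)=\operatorname{dist}(x,\mathcal B)$. By (5.2) with $r=\delta R/4$, the region $\{d\ge\delta R\}$ contributes at most $C_\delta R^\kappa$.

If $d(x)<\delta R$, choose $y\in\mathcal B$ with $|x-y|\le\max\{2d(x),1\}$. Let $i$ be the index with $y\in\mathcal B_i$, and choose $y'\in\mathcal S_i$ with $|y-y'|\le2^i$. There are three cases.

- Suppose that $2^i>\delta R$. Then $|x-y|\le2/M(y)$, so $\rho(x)\ge c/M(y)\ge c\delta R$. All these points together contribute at most $C_\delta R^\kappa$.

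- Suppose that $2^i\le\delta R$ and $|x-y|\le1/M(y)$. Then $\rho(x)\ge c2^i$ and $|x-y'|\le3\cdot2^i$. For each $y'$, these points contribute at most $C\varphi(y')(\delta R)^\kappa$.

- Suppose that $2^i\le\delta R$ and $|x-y|>1/M(y)$. Then $|x-y'|\le4d(x)\le4\delta R$. The points of this kind with $|x-y'|\asymp2^j$ are covered by a bounded number of balls of radius $c2^j$ to which (5.2) applies. Summing over $j$ gives again at most $C\varphi(y')(\delta R)^\kappa$ for each $y'$.

Thus (5.4) becomes
$$Z\le C\delta^\kappa Z+C_\delta .$$
Fix $\delta$ with $C\delta^\kappa\le\frac12$, and let $R\to\infty$. We conclude that $\bigcup_i\mathcal S_i$ is finite. Hence $\mathcal B$ is bounded.

*Step 3. Integrability of the forces.* For large $j$, cover the annulus $\{2^j\le|x|<2^{j+1}\}$ by a bounded number of balls $B_{r/2}(z)$ centred in it, with $r=2^{j-3}$. By Step 2, (5.2) applies to each of them.

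Put $m_j=\int_{B_{2^j}}g$. By (2.3), $r^\lambda\inf_{B_{3r}(z)}v\ge cm_{j+2}$. Whenever the term $C/\ell$ occurs in (5.2), inequality (5.3) therefore gives
$$m_{j+2}-m_{j-1}\ge c\ell^a\ge c'm_{j+2}.$$
Along the indices $j$ for which this happens, $m_{j+2}$ grows at least geometrically. Since $\ell\ge cm_{j+2}^{1/a}$, the sum of all the terms $1/\ell$ is finite. Hence
$$\int_{\mathbb R^n}v^p|\nabla v|\le C\int_{\mathbb R^n}\rho^{-n-1}<\infty.$$
By Lemma 3.2(ii), the solution is a profile. ∎

**Proof of Theorems 1.1 and 1.3.** There is $N=N(n,s,p,\gamma)$ such that no solution, in any domain, has an $N$-bad point. Otherwise, rescale at $N$-bad points with $N\to\infty$. By compactness and Proposition 5.1, a subsequence converges to a profile. The points are then $\varepsilon_0$-regular for large $N$, a contradiction.

So Proposition 4.3 applies to every nontrivial solution in $B_4$. This proves Theorem 1.3.

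For Theorem 1.1 we may assume that $R=1$, by scaling. We have $M^a=\max\{u,v^{(p+1)/(q+1)}\}$, and $\inf_{B_1}v\le C\inf_{B_3}v$ by (P1). Hence (4.6) gives (1.3). Moreover, $\gamma(q+1)>n=a(q+1)$ and $\lambda(p+1)>n=b(p+1)$. So each term in (1.5) has energy bounded independently of $\ell$, which gives (1.4). ∎

**Proof of Corollary 1.4.** By (2.3), a nontrivial entire solution is positive, and
$$R^\lambda\inf_{B_R}v\ge c\int_{B_1}g>0\qquad\text{for }R\ge1.$$
Letting $R\to\infty$ in (1.3) shows that $u$ and $v$ are bounded. Proposition 5.1 gives the symmetry. Lemma 3.1 gives the decay, since $\gamma$ may be taken arbitrarily close to $\gamma_0$. ∎
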